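\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmnn}{Theorem}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diag}{diag}

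\begin{document}

\title{Heights of Higher-Codimensional Heegner Cycles over Unitary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Gross, Kohnen, and Zagier proved in \cite{GKZ} that the height pairings of Heegner divisors on a modular curve are the Fourier coefficients of a modular form in two variables, whose spectral components are central derivatives of $L$-functions. There are two ways to go further.

The first is to raise the weight. Heegner divisors are then replaced by Heegner cycles on Kuga--Sato varieties, whose heights are studied in \cite{Zh}, \cite{X}, and \cite{Q}. In \cite{Ze}, Zemel views these cycles as Heegner divisors with coefficients in a local system and proves their modularity in a class group defined through singular theta lifts. He also sets the goal of treating universal families over bases of higher dimension.

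The second is to raise the dimension, as in Kudla's program \cite{Ku}. Here Li and Liu (\cite{LL1}, \cite{LL2}) proved the arithmetic inner product formula for $U(r,r)$, and obtained cases of the Beilinson--Bloch conjecture. Their theorem concerns only the minimal weight. It therefore applies to symmetric powers of elliptic curves, but not to those of newforms of weight above 2. Liu (\cite{L2}, \cite{L3}) has recently formulated the inner product formula for general weights, with results for unitary groups in two variables, where the base is a curve. The present paper raises the weight and the dimension simultaneously.

Let $F\neq\Q$ be a totally real field of degree $d$, let $\K$ be an imaginary quadratic field in which the prime divisors of $2\,\mathrm{disc}(F)$ split, and put $E=F\K$. We consider cuspidal automorphic representations $\pi$ of the group $U(r,r)$ for $E/F$ with the following properties:
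\begin{enumerate}[$(a)$]
\item At every real place, $\pi$ is a holomorphic discrete series representation whose infinitesimal character has $r$ positive and $r$ negative entries.
\item At every finite place, $\pi$ is tempered.
\item (Heegner hypothesis) At every place over a prime which does not split in $\K$, $\pi$ has a vector fixed by the stabilizer of the standard lattice.
\end{enumerate}
There is no bound on the weight, or on the ramification at the primes which split in $\K$. The root number of such a representation is $(-1)^{rd}$, so we take $r$ and $d$ to be odd.

Let $X$ be a unitary Shimura variety of dimension $2r-1$, and let $W \to X$ be the Kuga--Sato type variety attached to the weight of $\pi$. It carries special cycles $Z(T,P,\phi)$, indexed by a positive definite Hermitian matrix $T$, a harmonic polynomial $P$, and a Schwartz function $\phi$. For $r=1$ these are Heegner cycles of the kind considered in \cite{Ze}. We work with certain \emph{admissible pairs} $(\phi_{1},\phi_{2})$ of Schwartz functions (Definition \ref{adm}), which suffice to detect every $\pi$ as above. Our first result is Theorem \ref{modular}:

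\begin{thmnn}
For an admissible pair, the cycles $Z(T_{i},P_{i},\phi_{i})$ are homologically trivial. Their height pairings are the Fourier coefficients of a vector-valued modular form on $U(r,r) \times U(r,r)$, holomorphic in the first variable and anti-holomorphic in the second.
\end{thmnn}

The main result evaluates the spectral components of this form (Theorem \ref{main} and Corollary \ref{BB}):

\begin{thmnn}
Let $\pi$ satisfy $(a)$, $(b)$, and $(c)$. There are finite combinations $\Theta_{1}$ and $\Theta_{2}$ of special cycles on $W$ whose height pairing equals $L'(\frac{1}{2},\pi)$ times a non-zero product of local zeta integrals and constants. If $L'(\frac{1}{2},\pi)\neq0$, then $W$ carries a homologically trivial cycle of infinite order in the Chow group, which remains non-zero after localization at the Hecke eigenvalues of $\pi$.
\end{thmnn}

The last assertion is the non-vanishing predicted by the Beilinson--Bloch conjecture in analytic rank one. It depends on no unproved hypothesis, and in particular not on the modularity of the cycles in the Chow group. It applies, for example, to twists of the fifth symmetric power of Ramanujan's $\Delta$ over $E$ (Corollary \ref{sym}). By the height pairing we mean a sum of local indices on a regular integral model. It equals the Beilinson--Bloch height whenever the latter is defined (Lemma \ref{height}).

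\medskip

We use the strategy of \cite{LL1}, and we take from the literature the arithmetic Siegel--Weil formula with trivial coefficients (Theorem \ref{ASW}). Two further ingredients are needed. The first is a differential equation (Proposition \ref{diffeq}) for the unitary analogs of the forms of Funke and Millson \cite{FM}. It shows that the entire arithmetic Siegel--Weil formula can be differentiated, by a holomorphic differential operator of the type studied in \cite{Ib}, to give heights on $W$. The second is a choice of Schwartz functions at the split primes for which the vertical intersections vanish for an elementary geometric reason (Proposition \ref{flat}). It replaces the trace formula arguments used at this point in \cite{LL2}, and it also forces the cycles to be homologically trivial.

There are four sections. Section \ref{Cycles} introduces the varieties, the cycles, and the pairing. Section \ref{Theta} proves the differential equation and expresses the archimedean indices through theta functions. Section \ref{Finite} treats the finite places. Section \ref{Main} proves the two theorems and compares them with other works.

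\section{Special Cycles in Universal Families \label{Cycles}}

This Section sets up the objects of the paper. We keep $F$, $\K\subseteq\C$, and $E$ as above, with $r$ and $d>1$ odd, and put $n=2r$. Fix a finite set $R$ of at least two primes which split in $\K$, containing the prime divisors of $2\,\mathrm{disc}(F)$. Let $\Sigma$ be the set of places of $F$ over the primes which split in $\K$ and are not in $R$. A real place $\tau$ of $F$ is identified with its extension to $E$ which is the identity on $\K$. We write $\A$ for the adeles of $F$, and $\psi$ for the standard additive character.

\subsection{Weights and Holomorphic Forms}

Let $\V$ be the Hermitian module of rank $n$ over $\A_{E}$ which is positive definite at the real places and split at the finite ones, and let $H$ be its unitary group. As $rd$ is odd, $\V$ is incoherent. For each real place $\tau$ there is a Hermitian space $V^{\tau}$ over $E$ which has signature $(n-1,1)$ at $\tau$ and agrees with $\V$ elsewhere. We put $\langle x,y \rangle=\Tr_{E/\Q}(x,y)$, and extend this form bilinearly to complexifications and tensor powers.

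For $e\geq1$ let $G_{e}=U(e,e)$, and let $G=G_{r}$. The Siegel parabolic subgroup of $G_{e}$ consists of the elements $\bp=\bn(b)\bm(a)$. In the Weil representation on $\cS(\V^{e})$, with trivial splitting characters, they act by
\[\omega(\bp)\phi(x)=|\det a|_{E}^{r}\,\psi\big(\tr bT(x)\big)\phi(xa),\]
where $T(x)$ is the moment matrix of $x$. For a Hermitian matrix $T$ and $\bp \in G_{e}(F_{\infty})$ put
\[\mathrm{W}_{T}(\bp)=|\det a|_{E}^{r}\,\psi(\tr bT)\,e^{-2\pi\Tr_{F/\Q}\tr({}^{t}\overline{a}Ta)}.\]
The Gaussian $\phi^{0}(x)=e^{-\pi\sum_{j}\langle x_{j},x_{j} \rangle}$ on $\V_{\infty}^{e}$ satisfies $\omega(\bp)\phi^{0}(x)=\mathrm{W}_{T(x)}(\bp)$. The standard maximal compact subgroup $K_{\infty}$ acts on $\phi^{0}$ by a character, which we denote $\kappa$.

Fix an irreducible representation $\sV$ of the compact group $H(F_{\infty})$ for which
\[\pi_{\sV}=\big(\cS(\V_{\infty}^{r})\otimes\sV\big)^{H(F_{\infty})}\]
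is non-zero. Call a polynomial on $\V_{\infty}^{r}$ \emph{harmonic} if it is killed by all the invariant Laplacians $\langle\nabla_{i},\alpha\nabla_{j}\rangle$ with $\alpha \in E$. Let $\cP$ be the space of equivariant harmonic polynomial maps $\V_{\infty}^{r}\to\sV$. We recall the following facts from \cite{KV}. The representation $\pi_{\sV}$ is irreducible, with lowest $K_{\infty}$-type $\cP\phi^{0}$. The elements of $\cP$ are homogeneous of a common degree $k_{\tau}$ in the variables at $\tau$. As $\sV$ varies, $\pi_{\sV}$ runs through the representations in condition $(a)$. Put $k=\sum_{\tau}k_{\tau}$, and fix an embedding of $\sV$ into the $k$th tensor power of $\V_{\infty}\otimes_{\mathbb{R}}\C$. For $P\in\cP$ and $a \in GL_{r}(E_{\infty})$ we write $P^{a}(x)=P(xa)$.

For $\alpha \in E$, let $q_{\alpha}\in\V\otimes\V$ be the tensor which corresponds under $\langle\cdot,\cdot\rangle$ to multiplication by $\alpha$. By classical invariant theory, every $P\in\cP$ is a complex linear combination of permutations of tensors
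\begin{equation}
\alpha_{1}x_{j_{1}}\otimes\ldots\otimes\alpha_{s}x_{j_{s}} \otimes q_{\beta_{1}}\otimes\ldots\otimes q_{\beta_{t}},\qquad s+2t=k, \label{universal}
\end{equation}
multiplied by products of scalars $\langle\alpha x_{i},x_{j}\rangle$. We fix such expressions, linearly in $P$, and let $\overline{P}$ be the expression with conjugated coefficients. These expressions make sense on every Hermitian space of rank $n$. All such spaces become isomorphic over an algebraically closed field, so $P$ is harmonic on each of them. For the same reason, given $P_{1}$ and $P_{2}$ in $\cP$ there is a polynomial $Q_{P_{1},P_{2}}$ on Hermitian $n \times n$ matrices such that
\begin{equation}
\big\langle P_{1}(x_{1}),\overline{P}_{2}(x_{2})\big\rangle=Q_{P_{1},P_{2}}\big(T(x_{1},x_{2})\big) \label{Qdef}
\end{equation}
for $r$-tuples $x_{1}$ and $x_{2}$ in any of these spaces.

Let $K_{f} \subseteq G(\A_{f})$ be compact and open. Strong approximation for $SU(r,r)$, Hilbert's Theorem 90, and the Chebotarev theorem give
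\[G(\A)=G(F)G(F_{\infty})G(\A_{\Sigma})K_{f}.\]
Consider the linear maps $P\mapsto\mathcal{F}_{P}$ from $\cP\cong\cP\phi^{0}$ to smooth functions on $G(F) \backslash G(\A)/K_{f}$ which are $K_{\infty}$-equivariant and have an expansion
\begin{equation}
\mathcal{F}_{P}(\bp g)=\sum_{T\gg0}c_{\mathcal{F}}(T,P^{a},g)\,\mathrm{W}_{T}(\bp) \label{Fourier}
\end{equation}
for $\bp=\bn(b)\bm(a) \in G(F_{\infty})$ and $g \in G(\A_{\Sigma})$, with $c_{\mathcal{F}}$ linear in the second variable. These are vector-valued holomorphic Hermitian modular forms. They form a finite-dimensional space $\mathcal{M}(K_{f})$, whose elements are determined by their coefficients $c_{\mathcal{F}}$.

\subsection{Kuga--Sato Type Varieties}

Choose a lattice $\Lambda=\prod_{v}\Lambda_{v}$ in $\V_{f}$ which is self-dual for $\Tr_{E/F}(\cdot,\cdot)$, and an integer $N\geq2$. Let $U=\prod_{v}U_{v}$ be the subgroup of the stabilizer of $\Lambda$ which acts trivially on $\Lambda/p^{N}\Lambda$ for all $p \in R$.

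The principally polarized Abelian schemes $A_{0}$ with an action of $\mathcal{O}_{E}$, of the CM type induced from $\K$, form a finite \'{e}tale stack over $\mathcal{O}_{E}$. We add a full level structure at an odd prime outside $R$ and normalize. This gives a disjoint union $\mathcal{Y}$ of spectra of rings of integers, \'{e}tale over $\mathcal{O}_{E}$ at the primes in $R$.

Let $\cX$ be the base change to $\mathcal{Y}$ of the integral model of level $U$ from Sections 4 and 5 of \cite{RSZ}. It carries a second Abelian scheme $A$, of relative dimension $nd$, with an action of $\mathcal{O}_{E}$ and a quasi-polarization. The signature of $A$ is that of $A_{0}^{n}$, with one copy of the structural embedding of $\mathcal{O}_{E}$ replaced by its conjugate. On the generic fiber $X$, the level structure identifies the module of $\mathcal{O}_{E}$-linear maps between the Tate modules of $A_{0}$ and $A$ with $\Lambda$, modulo $U$. We use the following properties from \cite{RSZ}. The matching condition required there holds since the primes in $R$ split in $\K$ (compare also \cite{HT}).
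\begin{enumerate}[$(M1)$]
\item The scheme $\cX$ is regular of dimension $n$, and is flat and projective over $\mathcal{O}_{E}$. It is smooth over $\mathcal{Y}$ outside $R$. At the ramified places this is the exotic smooth model.
\item Let $w$ be a place of the base field $E$, lying over a place $v$ of $F$ and a prime $p \in R$. Over $\mathcal{O}_{E,w}$, one of the two places $u$ of $E$ over $v$ has the property that $A_{0}[u^{\infty}]$ is \'{e}tale and $A[u^{\infty}]$ is one-dimensional. The level structure at $v$ is a Drinfeld level structure
\[\eta:\Lambda_{u}/p^{N}\to\Hom_{\mathcal{O}_{E}}\big(A_{0}[p^{N}],A[p^{N}]\big)_{u}.\]
\item The complex manifold $X_{\tau}$ is a disjoint union of compact quotients of the ball $\mathcal{D}$ of negative lines in $V^{\tau}_{\tau}$. The local system $\Hom_{E}(H_{1}A_{0},H_{1}A)$ is the one defined by $V^{\tau}$. At $\zeta\in\mathcal{D}$, the line $\zeta$ has Hodge types $(-1,1)$ and $(1,-1)$, and its orthogonal complement in $V^{\tau}_{\infty}$ has type $(0,0)$.
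\end{enumerate}

Put $B=A_{0} \times_{\cX} A$. Let $\cW$ be the $k$th fibered power of $B$ over $\cX$, and let $W$ be its generic fiber. A quasi-homomorphism $x:A_{0} \to A$ defines a rational divisor class $\ell(x)$ on $B$, the pull-back of the Poincar\'{e} class of $A$. On cohomology, $\ell$ is the inclusion of $\Hom_{E}(H_{1}A_{0},H_{1}A)$ into $H^{1}A_{0} \otimes H^{1}A \subseteq H^{2}B$. This summand is cut out by an idempotent of $E\otimes_{\Q}E$. Hence each $q_{\alpha}$ is the class of a fixed rational combination of products of Poincar\'{e} classes on $A_{0}^{2}$ and on $A^{2}$, twisted by elements of $\mathcal{O}_{E}$. Equation \eqref{universal} thus attaches to $P\in\cP$, and to an $r$-tuple $x$ of $E$-linear quasi-homomorphisms over an $\cX$-scheme $C$, a polynomial $P(x)$ of degree $k$ in divisor classes on $\cW_{C}$.

Let $c_{B}$ be the class of the product quasi-polarization of $B$. By symplectic linear algebra, a rational multiple of $c_{B}^{\dim(B/\cX)-2}$ integrates against $\ell(x)\ell(y)$ on the fibers to give $\langle x,y \rangle$, for all cohomological $x$ and $y$. Let $\Xi$ be the product of these classes over the $k$ factors of $\cW$.

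\subsection{Schwartz Functions and Special Cycles}

Let $v$ be a place of $F$ which splits as $v^{+}v^{-}$ in $E$. A basis of $\Lambda_{v}$ identifies $H(F_{v})$ with $GL_{n}(F_{v})$. It identifies $x\in\V_{v}^{r}$ with a pair $(x^{+},x^{-})$ of matrices of sizes $n \times r$ and $r \times n$, in such a way that $hx=(hx^{+},x^{-}h^{-1})$ and $T(x)=x^{-}x^{+}$. The partial Fourier transform
\[\widehat{\phi}\binom{x^{-}}{\xi}=\int\phi(x^{+},x^{-})\psi(\tr\xi x^{+})dx^{+}\]
gives the usual model on $\cS\big(M_{n}(F_{v})\big)$. In it $G(F_{v}) \cong GL_{n}(F_{v})$, and
\begin{equation}
\omega(g,h)\widehat{\phi}(Y)=|\det g|^{-r}|\det h|^{r}\widehat{\phi}(g^{-1}Yh). \label{GJmodel}
\end{equation}
Here the unipotent radical of the Siegel parabolic subgroup consists of the block matrices $u(y)=\big(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\big)$.

Now let $v$ lie over $p \in R$. Choose $\beta \in F_{v}^{\times}$ such that $\beta p^{N}\mathcal{O}_{v}$ is the largest ideal on which $\psi$ is trivial, and put $\chi(y)=\psi(-\beta\tr y)$. Let $J$ be the group of elements of $GL_{n}(\mathcal{O}_{v})$ which are congruent to some $u(y)$ modulo $p^{N}$. We regard $\chi$ as a character of $J$. With $e_{1}=\big(\binom{1}{0},(1\ 0)\big)$ and $e_{2}=\big(\binom{0}{1},(0\ 1)\big)$ we define
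\begin{equation}
\phi_{i,v}=\sum_{y \in M_{r}(\mathcal{O}_{v}/p^{N})}\chi(y)\mathbf{1}_{u(y)e_{i}+p^{N}\Lambda_{v}^{r}},\qquad i=1,2. \label{test}
\end{equation}
Both functions satisfy $\omega(h)\phi_{i,v}=\chi(h)^{-1}\phi_{i,v}$ for $h \in J \subseteq H(F_{v})$. We have
\begin{equation}
u(y)e_{1}=\Big(\tbinom{1}{y},(1\ \ 0)\Big),\qquad u(y)e_{2}=\Big(\tbinom{0}{1},(-y\ \ 1)\Big). \label{support}
\end{equation}
If we interchange $v^{+}$ with $v^{-}$, and the two blocks of the basis with one another, then $\phi_{2,v}$ takes the form of $\phi_{1,v}$, with $-\beta$ in place of $\beta$. We refer to this as \emph{the symmetry}.

\begin{lem}
Let $v$ lie over a prime in $R$.
\begin{enumerate}[$(i)$]
\item If $x_{i}$ is in the support of $\phi_{i,v}$ for $i=1,2$, then $T(x_{1})$, $T(x_{2})$, and $T(x_{1},x_{2})$ are invertible.
\item The function $\widehat{\phi}_{1,v}$ is supported on $\diag(1,\beta)J$. Its value at $\diag(1,\beta)j$ is a non-zero constant times $\chi(j)^{-1}$.
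\item Let $g \in G(F_{v})$ and $x\in(V^{\tau})^{r}$. If $\omega(g)\phi_{i,v}(x)\neq0$, then the components of $x$ are linearly independent over $E$.
\end{enumerate} \label{testprop}
\end{lem}

\begin{proof}
Part $(i)$ is clear from Equation \eqref{support}. For part $(ii)$, write $\xi=(\xi_{1}\ \xi_{2})$. The transform vanishes unless $x^{-}\equiv(1\ 0)$ modulo $p^{N}$ and $\xi/\beta$ is integral. It is then a constant times $\psi(\tr\xi_{1})\sum_{y}\psi\big(\tr(\xi_{2}-\beta)y\big)$, which gives the assertion. By part $(ii)$ and Equation \eqref{GJmodel}, the transform of $\omega(g)\phi_{1,v}$ is supported on invertible matrices. Hence $x^{-}$ has rank $r$ on the support of $\omega(g)\phi_{1,v}$. This and the symmetry give part $(iii)$.
\end{proof}

\begin{defn}
A pair of functions $\phi_{1},\phi_{2}\in\cS(\V_{f}^{r})$ is \emph{admissible} if $\phi_{i}$ is the product of the functions from Equation \eqref{test} at the places over $R$, of an arbitrary $U$-invariant function on $\V_{\Sigma}^{r}$, and of the characteristic functions of $\Lambda_{v}^{r}$ at the remaining places. \label{adm}
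\end{defn}

For a $U$-invariant $\phi\in\cS(\V_{f}^{r})$, let $M$ be the least positive integer such that $\phi$ is supported in $M^{-1}\Lambda^{r}$. Given $T\gg0$ of size $r$, let $\cZ(T)\to\cX$ be the scheme of the tuples $x \in M^{-1}\Hom_{\mathcal{O}_{E}}(A_{0},A)^{r}$ with $T(x)=T$. It is finite and unramified over $\cX$, and its generic fiber is smooth of dimension $r-1$. Through the level structure, $\phi(x)$ is a locally constant function on this generic fiber, and so it defines a cycle $Z(T,\phi)$ there. We pull this cycle back to the Abelian scheme, cap with $P(x)$, and push forward. The result is the \emph{special cycle}
\[Z(T,P,\phi) \in CH^{r+k}(W)_{\C}.\]
It is defined as a class with support over the image of $Z(T,\phi)$.

Assume that $\phi$ belongs to an admissible pair. We extend $Z(T,\phi)$ to a cycle on $\cZ(T)$ as follows. At a place $w$ of $E$ which is split over $F$ we take the Zariski closure. At any other place, $\cZ(T)$ is open and closed in a fibered product of $r$ Kudla--Rapoport divisors, and we take the class of their derived intersection, as in \cite{LZ}, \cite{LL1}, and \cite{LL2}. Capping with $P(x)$ as before gives an extension $\cZ(T,P,\phi)$ of $Z(T,P,\phi)$ to $\cW$.

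Let $CH^{0}$ be the space of homologically trivial classes in $CH^{r+k}(W)_{\C}$ on which pull-back under multiplication by an integer $m$, on any one of the $2k$ factors $A_{0}$ or $A$, acts as $m$. Quasi-isogenies act on this space (see \cite{DM}). Hence so does the spherical Hecke algebra $\mathbb{T}$ of $H(\A_{\Sigma})$. On special cycles, $t\in\mathbb{T}$ acts by replacing $\phi$ with $\omega(t)\phi$.

\subsection{The Height Pairing}

Let $\cZ_{1}$ and $\cZ_{2}$ be cycles of codimension $r+k$ on $\cW$, with complex coefficients. Assume that their generic fibers $z_{1}$ and $z_{2}$ are homologically trivial and lie over disjoint closed subsets of $X$. The codimensions of $\cZ_{1}$ and $\Xi\overline{\cZ}_{2}$ add up to $\dim\cW$. Choose currents $g_{\tau}$ on $W_{\tau}$, smooth near $z_{2}$, with $dd^{c}g_{\tau}+\delta_{z_{1}}=0$, and define
\begin{equation}
\langle\cZ_{1},\cZ_{2}\rangle=\sum_{\tau}\int_{\Xi\overline{z}_{2}}g_{\tau}+\sum_{w}\big(\cZ_{1}\cdot\Xi\overline{\cZ}_{2}\big)_{w}\log q_{w}. \label{pairing}
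\end{equation}
Here $w$ runs over the finite places of $E$, $q_{w}$ is the size of the residue field, and the bar conjugates the coefficients. This is the arithmetic intersection number from \cite{GiS}, for Green currents of zero curvature. Its terms are the \emph{local indices}.

A cycle on $\cW$ is \emph{flat} at $w$ if its intersection number with every cycle of complementary dimension in the fiber over $w$ vanishes. The Beilinson--Bloch height of $z_{1}$ and $\Xi\overline{z}_{2}$ is defined by Equation \eqref{pairing} for extensions which are flat everywhere \cite{Bei}. The existence of such extensions is conjectural in general, but we need less.

\begin{lem}
Assume that at every $w$, at least one of $\cZ_{1}$ and $\cZ_{2}$ is flat.
\begin{enumerate}[$(i)$]
\item If $z_{1}$ and $z_{2}$ admit extensions which are flat everywhere, then $\langle\cZ_{1},\cZ_{2}\rangle$ is their Beilinson--Bloch height.
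\item If $z_{1}$ and $z_{2}$ both vanish in $CH^{r+k}(W)_{\C}$, then $\langle\cZ_{1},\cZ_{2}\rangle=0$.
\end{enumerate} \label{height}
\end{lem}

\begin{proof}
Flatness is preserved by conjugation and by multiplication by $\Xi$, so we omit these from the notation. For $(i)$, let $\cZ_{i}+C_{i}$ be flat at $w$, with $C_{i}$ vertical, and say that $\cZ_{1}$ is flat there. Then $(\cZ_{1}+C_{1})\cdot(\cZ_{2}+C_{2})=\cZ_{1}\cdot(\cZ_{2}+C_{2})=\cZ_{1}\cdot\cZ_{2}$ at $w$.

In $(ii)$, the arithmetic class of $\cZ_{i}$ is the sum of vertical cycles $C_{i,w}$ and the class of a $dd^{c}$-closed current. The latter is orthogonal to every class of zero curvature. Hence the pairing equals $\sum_{w}(C_{1,w} \cdot C_{2,w})\log q_{w}$. But $C_{1,w} \cdot C_{2,w}$ equals both $\cZ_{1} \cdot C_{2,w}$ and $C_{1,w}\cdot\cZ_{2}$, and one of these numbers is 0.
\end{proof}

\section{A Differential Equation for Theta Forms \label{Theta}}

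In this Section we fix a real place $\tau$ and write $V=V^{\tau}$. We show that the lowering operator takes the theta form of weight $\cP$ to a $dd^{c}$-exact form on $W_{\tau}$, with an explicit primitive. This yields a formula for the local index at $\tau$.

\subsection{The Basic Forms}

For $1 \leq j \leq e$, let $\sL_{j}$ be the element $\frac{1}{2}\big(\begin{smallmatrix}1&-i\\-i&-1\end{smallmatrix}\big)$ in the $j$th diagonal copy of $\mathfrak{sl}_{2}(\C)$ in the complexified Lie algebra of $G_{e}(F_{\tau})$. Put $\sL=\sum_{j}\sL_{j}$. Given $a \in GL_{e}(E_{\infty})$ and $t>0$, let $a_{t}$ be obtained from $a$ by multiplying its component at $\tau$ by $\sqrt{t}$. Suppose that a function $f$ on $G_{e}(F_{\infty})$ satisfies $f(\bn(b)g)=\psi(\tr bT)f(g)$, and has weight $ne+l$ under the diagonal $SO(2)$ at $\tau$. The classical formula for the lowering operator then reads
\begin{equation}
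t\frac{d}{dt}\,\frac{f(\bm(a_{t}))}{t^{l/2}\mathrm{W}_{T}(\bm(a_{t}))}=\frac{(\sL f)(\bm(a_{t}))}{t^{l/2}\mathrm{W}_{T}(\bm(a_{t}))}. \label{lowering}
\end{equation}
The analogous formula holds for $\sL_{j}$, with only the $j$th column scaled.

For one vector $x \in V_{\infty}$ and $\zeta\in\mathcal{D}$, let $\varphi^{0}(x,\zeta)$ be the Gaussian of the majorant at $\zeta$. Let $\varphi^{1}(x,\zeta)$ be the Kudla--Millson form, a closed real $(1,1)$-form on $\mathcal{D}$. We have $dd^{c}\varphi^{0}=-\omega(\sL)\varphi^{1}$ (see \cite{KM}, \cite{BF}, and \cite{GS}). For $x \in V_{\infty}^{e}$ put
\[\varphi(x)=\bigwedge_{j}\varphi^{1}(x_{j}),\qquad\nu_{j}(x)=\varphi^{0}(x_{j})\bigwedge_{i \neq j}\varphi^{1}(x_{i}),\qquad\nu=\sum_{j}\nu_{j}.\]
Then $K_{\infty}$ acts on $\varphi$ by $\kappa$, and
\begin{equation}
dd^{c}\nu=-\omega(\sL)\varphi. \label{scalar}
\end{equation}

Let $\nabla_{j}$ be the gradient in $x_{j}$ with respect to $\langle\cdot,\cdot\rangle$, and define the vector-valued operator
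\[D_{j}=\frac{1}{2}\Big(x_{j}-\frac{\nabla_{j}}{2\pi}\Big).\]
The components of the $D_{j}$ commute with one another. On the definite space $\V_{\infty}$ we have $P(D)\phi^{0}=P\phi^{0}$ for harmonic $P$. For $e=r$ and $P\in\cP$ we set
\[\varphi_{P}=P(D)\varphi,\qquad\nu_{P}=P(D)\nu.\]
The first of these is the form of Funke and Millson \cite{FM}, in the unitary setting (see also \cite{BMM}). As $D$ is invariant under the unitary group of $V_{\infty}$, the form $\varphi_{P}$ is closed for the flat connection. The group $K_{\infty}$ acts on the forms $\varphi_{P}$ as it does on the functions $P\phi^{0}$. The components of $D_{j}$ along $\zeta$ annihilate $\varphi$ and $\nu$. Hence $\varphi_{P}$ and $\nu_{P}$ take their values in the part of $\sV$ of Hodge type $(0,0)$.

We identify $\sV$-valued forms on $X_{\tau}$ with forms on $W_{\tau}$ which are translation-invariant along the fibers, using the flat structure of this bundle of real tori. This identification commutes with $d$. The type of a form on $W_{\tau}$ is the sum of its type on $X_{\tau}$, its Hodge type, and $(k,k)$. In particular, the operator $d^{c}$ on $W_{\tau}$ is \emph{not} the one obtained from the flat connection and the types on $X_{\tau}$. The following equation therefore does not follow by applying $P(D)$ to Equation \eqref{scalar}.

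\begin{prop}
With respect to the complex structure of $W_{\tau}$, we have
\[dd^{c}\nu_{P}=-\omega(\sL)\varphi_{P}\qquad\text{for every }P\in\cP.\] \label{diffeq}
\end{prop}

\begin{proof}
The variables at the other real places are only parameters, and we suppress them. By invariance it suffices to work at one point $\zeta$. Take an orthonormal basis of $V_{\tau}$, indexed by $0 \leq b \leq n-1$, in which the vector of index 0 spans $\zeta$. The index $\alpha$ will run from 1 to $n-1$.

Let $D_{bj}$ and $D'_{bj}$ be the components of $D_{j}$ in $V_{\tau}\otimes_{\mathbb{R}}\C=V_{\tau} \oplus V_{\tau}^{*}$. Let $\partial_{bj}$ and $\partial'_{bj}$ be the components of $x_{j}+\nabla_{j}/2\pi$, normalized so that the only non-zero commutators are $[\partial_{bj},D_{bj}]=[\partial'_{bj},D'_{bj}]=1$. The Gaussian $\gamma$ of the majorant is killed by $\partial_{\alpha j}$, $\partial'_{\alpha j}$, $D_{0j}$, and $D'_{0j}$. For $b \neq c$, the elementary matrix $E_{bc}\in\mathfrak{gl}(V_{\tau})$ acts in the Weil representation as $\sum_{j}(D'_{bj}\partial'_{cj}-D_{cj}\partial_{bj})$. We write $P$ for $P(D)$, and $P_{bj}$ and $P'_{bj}$ for its derivatives with respect to $D_{bj}$ and $D'_{bj}$. The equivariance of $P$ says that $E_{bc}$ acts on its values by
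\begin{equation}
E_{bc}P=\sum_{j}\big(D_{cj}P_{bj}-D'_{bj}P'_{cj}\big). \label{equiv}
\end{equation}

Let $\xi_{\alpha}$ and $\xi'_{\alpha}$ be the 1-forms dual to $E_{0\alpha}$ and $E_{\alpha0}$, and put
\[\sigma_{j}=\sum_{\alpha}\xi_{\alpha}D_{\alpha j},\quad\sigma'_{j}=\sum_{\alpha}\xi'_{\alpha}D'_{\alpha j},\quad\Pi=\prod_{i}\sigma_{i}\sigma'_{i},\quad\Pi_{j}=\prod_{i \neq j}\sigma_{i}\sigma'_{i}.\]
Up to non-zero constants which do not depend on $P$, the form $\varphi_{P}$ is $P\Pi\gamma$, the form $\nu_{P}$ is $\mu=\sum_{j}P\Pi_{j}\gamma$, and $\omega(\sL)$ is $\sL_{0}=\sum_{b,j}\partial_{bj}\partial'_{bj}$. The differential is $d=\delta+\delta'+\epsilon+\epsilon'$, where
\[\delta=\sum_{j}\Big(D'_{0j}\sum_{\alpha}\xi_{\alpha}\partial'_{\alpha j}-\sigma_{j}\partial_{0j}\Big),\qquad\delta'=\sum_{j}\Big(\sigma'_{j}\partial'_{0j}-D_{0j}\sum_{\alpha}\xi'_{\alpha}\partial_{\alpha j}\Big)\]
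act on the Schwartz function, while $\epsilon=\sum_{\alpha}\xi_{\alpha}E_{0\alpha}$ and $\epsilon'=\sum_{\alpha}\xi'_{\alpha}E_{\alpha0}$ act on its values. The operators $\delta$ and $\delta'$ preserve Hodge types. By Griffiths transversality, the one of $\epsilon$ and $\epsilon'$ which involves the $(1,0)$-forms shifts Hodge types by $(-1,1)$, and the other shifts them by $(1,-1)$. Hence $\partial$ and $\overline{\partial}$ on $W_{\tau}$ are $\delta+\epsilon'$ and $\delta'+\epsilon$, in some order. We claim that
\begin{equation}
(\delta+\epsilon')(\delta'+\epsilon)\mu=-\sL_{0}(P\Pi\gamma). \label{Fock}
\end{equation}
This gives the proposition up to a constant which is independent of $P$. The constant is then fixed by the case $P=1$, which is Equation \eqref{scalar}.

Using Equation \eqref{equiv} and $\sigma_{i}^{2}=\sigma_{i}'^{2}=0$, we find
\[\delta'\mu=\sum_{j}\sigma'_{j}\partial'_{0j}P\Pi_{j}\gamma,\qquad\epsilon\mu=\sum_{j}\sigma_{j}P_{0j}\Pi_{j}\gamma,\qquad\epsilon'\mu=-\sum_{j}\sigma'_{j}P'_{0j}\Pi_{j}\gamma.\]
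The form $\epsilon\mu$ is divisible by every $\sigma_{i}$ and is killed by every $D'_{0i}$, so $\delta\epsilon\mu=0$. In the same way, $\epsilon'\delta'\mu=-\delta'\epsilon'\mu=0$. Put
\[S_{j}=\sum_{\alpha}\big(\xi_{\alpha}\xi'_{\alpha}P+\xi_{\alpha}\sigma'_{j}P'_{\alpha j}\big),\qquad S'_{j}=\sum_{\alpha}\sigma_{j}\xi'_{\alpha}P_{\alpha j},\qquad P''_{j}=\frac{\partial^{2}P}{\partial D_{0j}\partial D'_{0j}}.\]
On vectors killed by all the $D'_{0i}$, the operator $D'_{0i}\partial'_{0j}$ acts as $-1$ if $i=j$ and as 0 otherwise. Therefore
\[\delta\delta'\mu=-\sum_{j}\partial_{0j}\partial'_{0j}(P\Pi\gamma)-\sum_{j}S_{j}\Pi_{j}\gamma.\]
Differentiating Equation \eqref{equiv} for $E_{\alpha0}$ with respect to $D_{0j}$ evaluates $E_{\alpha0}P_{0j}$, and gives
\[\epsilon'\epsilon\mu=-\sum_{j}S'_{j}\Pi_{j}\gamma+\sum_{j}P''_{j}\Pi\gamma.\]
Finally, $\partial_{\alpha j}$ and $\partial'_{\alpha j}$ act on $P\Pi\gamma$ by differentiating $P\Pi$. As $P$ is harmonic, $\sum_{\alpha}\partial^{2}P/\partial D_{\alpha j}\partial D'_{\alpha j}=-P''_{j}$. The Leibniz rule thus yields
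\[\sL_{0}(P\Pi\gamma)=\sum_{j}\partial_{0j}\partial'_{0j}(P\Pi\gamma)+\sum_{j}(S_{j}+S'_{j})\Pi_{j}\gamma-\sum_{j}P''_{j}\Pi\gamma.\]
The last three formulae give Equation \eqref{Fock}.
\end{proof}

\subsection{Theta Functions and the Archimedean Index}

For a $U$-invariant $\phi\in\cS(\V_{f}^{r})$, the series
\[\theta_{\tau}(g,P,\phi)=\sum_{x \in V^{r}}\omega(g)(\varphi_{P}\otimes\phi)(x)\]
is an automorphic function of $g \in G(\A)$. Its values are closed forms of type $(r+k,r+k)$ on $W_{\tau}$. As usual, $\phi$ is translated by an element of $H(\A_{f})$ which depends on the connected component.

\begin{lem}
Let $f$ be a cusp form on $G(\A)$ which generates a multiple of $\pi_{\sV}$ under $G(F_{\infty})$. Then $\int\theta_{\tau}(g,P,\phi)\overline{f(g)}dg=0$. \label{dichotomy}
\end{lem}

\begin{proof}
By \cite{Pa}, an irreducible representation of $U(r,r)$ has a non-zero theta lift to $U(p,q)$ for exactly one signature with $p+q=n$. For $\pi_{\sV}$ this signature is $(n,0)$, and not $(n-1,1)$.
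\end{proof}

For a Schwartz form $\Psi$, write $\Psi^{\circ}(x)=\Psi(x)e^{\pi\sum_{j}\langle x_{j},x_{j} \rangle}$. Given $T$, $P$, $\phi$, and $a \in GL_{r}(E_{\infty})$, define the forms
\[\Omega(t)=t^{-k_{\tau}/2}\!\!\sum_{T(x)=T}\!\!\phi(x)\varphi_{P}^{\circ}(xa_{t}),\qquad\Upsilon(t)=t^{-k_{\tau}/2}\!\!\sum_{T(x)=T}\!\!\phi(x)\nu_{P}^{\circ}(xa_{t})\]
on $W_{\tau}$. The $T$th Fourier coefficient of $\theta_{\tau}$ at $\bm(a)$ is $\Omega(1)\mathrm{W}_{T}(\bm(a))$. Proposition \ref{diffeq} and Equation \eqref{lowering} give
\begin{equation}
t\frac{d}{dt}\Omega(t)=-dd^{c}\Upsilon(t). \label{transg}
\end{equation}

\begin{lem}
Assume that every $x \in V^{r}$ with $\phi(x)\neq0$ has linearly independent components. As $t\to\infty$, the forms $\Omega(t)$ converge weakly to a current $\Omega(\infty)$.
\begin{enumerate}[$(i)$]
\item If $T\gg0$, then $\Omega(\infty)$ differs from the current of integration over $Z(T,P^{a},\phi)$ by $dd^{c}$ of a current supported over $Z(T,\phi)$. Away from the preimage of $Z(T,\phi)$, the forms $\Omega(t)$ and $\Upsilon(t)$ tend to 0 exponentially, with all their derivatives.
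\item Otherwise this exponential decay holds everywhere.
\end{enumerate} \label{limit}
\end{lem}

\begin{proof}
Let $x^{\perp}$ be the projection of $x$ to $\zeta^{\perp}$, and let $-\rho(x,\zeta)\leq0$ be the sum of the norms of the projections of the $x_{j}$ to $\zeta$. Each of $\varphi^{\circ}$, $\varphi_{P}^{\circ}$, and $\nu_{P}^{\circ}$ is a polynomial in $x^{\perp}$ times $e^{-4\pi\rho}$. For $\zeta$ in a compact set and fixed $T$, the number of terms with $\rho \leq C$ is bounded by a polynomial in $C$. For independent $x$, the zero set $\mathcal{D}_{x}$ of $\rho$ is a ball of codimension $r$ if $T\gg0$, and is empty otherwise. This proves the assertions about decay. It also leaves locally only finitely many terms to consider.

As the polynomial in $\varphi^{\circ}$ has degree $2r$, we have
\[t^{-k_{\tau}/2}\varphi_{P}^{\circ}(xa_{t})=P(x^{\perp}a)\varphi^{\circ}(xa_{t})+O\big(t^{r-1}e^{-4\pi t\rho(xa,\zeta)}\big).\]
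The function $\rho$ vanishes non-degenerately along $\mathcal{D}_{x}$, so the error term is $O(1/t)$ locally in $L^{1}$. The Thom forms $\varphi^{\circ}(xa_{t})$ are locally bounded in $L^{1}$ and converge to $\delta_{\mathcal{D}_{x}}$ (see \cite{GS}). Moreover, $x^{\perp}=x$ on $\mathcal{D}_{x}$. Hence $\Omega(\infty)$ is the push-forward of the flat form $\phi(x)P^{a}(x)$ from the Abelian scheme over $Z(T,\phi)$. On that smooth projective variety, this form represents the cohomology class of the cycle $\phi(x)P^{a}(x)$. The $dd^{c}$-lemma completes the proof.
\end{proof}

\begin{cor}
Let $\phi$ belong to an admissible pair. Then the forms $\theta_{\tau}(g,P,\phi)$ are exact, and the cycles $Z(T,P,\phi)$ are homologically trivial. \label{homtriv}
\end{cor}

\begin{proof}
Let $\mathcal{F}_{P}(g)$ be the period of $\theta_{\tau}(g,P,\phi)$ over a fixed homology class. By part $(iii)$ of Lemma \ref{testprop}, Lemma \ref{limit} applies to $\omega(g)\phi$ for every $g \in G(\A_{f})$. By Equation \eqref{transg}, the class of $\Omega(t)$ does not depend on $t$. Hence $\mathcal{F}$ has the expansion from Equation \eqref{Fourier} for \emph{every} $g \in G(\A_{f})$, its coefficients being the periods of the classes of the cycles $Z(T,P,\omega(g)\phi)$. So $\mathcal{F}$ is a holomorphic cusp form, and $\mathcal{F}_{P}$ generates a multiple of the lowest weight module $\pi_{\sV}$. Taking $f=\mathcal{F}_{P}$ in Lemma \ref{dichotomy} gives $\int|\mathcal{F}_{P}|^{2}=0$.
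\end{proof}

By Hodge theory there is a pseudodifferential operator $\mathsf{G}$ on $W_{\tau}$ with $dd^{c}\mathsf{G}\alpha=-\alpha$ for every exact current $\alpha$ of pure type. We represent $\Xi$ by its flat form. For exact forms $\alpha_{1}$ and $\alpha_{2}$ of type $(r+k,r+k)$, put
\[\mathcal{G}_{\tau}(\alpha_{1},\alpha_{2})=\int_{W_{\tau}}\mathsf{G}\alpha_{1}\wedge\overline{\alpha}_{2}\wedge\Xi.\]
As $\alpha_{2}$ is $dd^{c}$-exact, $\mathsf{G}\alpha_{1}$ may be replaced here by any $dd^{c}$-primitive of $-\alpha_{1}$.

Now let $(\phi_{1},\phi_{2})$ be admissible, and let $\Omega_{i}$ and $\Upsilon_{i}$ be the forms attached to $T_{i}$, $P_{i}$, $\phi_{i}$, and $a_{i}$. The cycles $Z(T_{1},\phi_{1})$ and $Z(T_{2},\phi_{2})$ have disjoint images in $X$. Indeed, by part $(i)$ of Lemma \ref{testprop} the vectors $(x_{1},x_{2})$ which occur form a basis of $V$, and no line is orthogonal to a basis. By Lemma \ref{limit}, the integral
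\[I_{\tau}=\int_{1}^{\infty}\int_{W_{\tau}}\Big(\Upsilon_{1}(t)\wedge\overline{\Omega_{2}(t)}+\Omega_{1}(t)\wedge\overline{\Upsilon_{2}(t)}\Big)\wedge\Xi\ \frac{dt}{t}\]
therefore converges.

\begin{prop}
If $T_{1}$ and $T_{2}$ are totally positive, then the local index at $\tau$ of $Z(T_{1},P_{1}^{a_{1}},\phi_{1})$ and $Z(T_{2},P_{2}^{a_{2}},\phi_{2})$ equals
\[\mathcal{G}_{\tau}\big(\Omega_{1}(1),\Omega_{2}(1)\big)+I_{\tau}.\]
Otherwise this expression vanishes. \label{archindex}
\end{prop}

\begin{proof}
By Equation \eqref{transg} and Stokes' Theorem, the inner integral in $I_{\tau}$ is $t\frac{d}{dt}\mathcal{G}_{\tau}\big(\Omega_{1}(t),\Omega_{2}(t)\big)$. Our expression is thus the limit of $\mathcal{G}_{\tau}\big(\Omega_{1}(t),\Omega_{2}(t)\big)$ as $t\to\infty$. If some $T_{i}$ is not totally positive, this limit is 0 by Lemma \ref{limit}.

Otherwise, as $\mathsf{G}$ is pseudolocal, $\mathsf{G}\Omega_{1}(t)$ converges to $\mathsf{G}\Omega_{1}(\infty)$ weakly everywhere, and smoothly away from the preimage of $Z(T_{1},\phi_{1})$. A partition of unity shows that the limit is the value of $\Xi\wedge\overline{\Omega_{2}(\infty)}$ on $\mathsf{G}\Omega_{1}(\infty)$. Near the preimage of $Z(T_{2},\phi_{2})$, the latter current is a smooth $dd^{c}$-closed form. By part $(i)$ of Lemma \ref{limit}, it agrees there with a current $g_{\tau}$ as in Equation \eqref{pairing}. Since it is $dd^{c}$-closed, the same lemma allows us to replace $\Xi\wedge\overline{\Omega_{2}(\infty)}$ by the corresponding cycle.
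\end{proof}

\section{The Finite Places \label{Finite}}

Here we fix an admissible pair, put $\Phi=\phi_{1}\otimes\overline{\phi}_{2}\in\cS(\V_{f}^{n})$, and write $\cZ_{i}=\cZ(T_{i},P_{i},\phi_{i})$. We check the hypothesis of Lemma \ref{height} and compute the local indices. We then show that our choice of Schwartz functions does not annihilate the local zeta integrals.

\subsection{Vertical Cycles}

\begin{prop}
At every finite place $w$ of $E$, at least one of $\cZ_{1}$ and $\cZ_{2}$ is flat. The index of a flat one can be chosen to depend only on $w$. \label{flat}
\end{prop}

\begin{proof}
If $w$ does not lie over $R$, then $\cW$ is smooth and proper over $\mathcal{Y}$ at $w$. By Corollary \ref{homtriv} and smooth proper base change, the restriction of $\cZ_{i}$ to each special fiber is homologically trivial. Hence both cycles are flat.

Let $w$ lie over $v$ and $p \in R$, and suppose that the place $u$ from $(M2)$ is $v^{+}$. We show that $\cZ_{1}$ is flat. If $u=v^{-}$, the symmetry gives the same conclusion for $\cZ_{2}$.

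The source of $\eta$ is $(\mathcal{O}_{v}/p^{N})^{n}$. Let $\Lambda'$ be the span of its last $r$ basis vectors. For a free direct summand $\mathfrak{l}$ of rank one, let $Y_{\mathfrak{l}}$ be the closed subscheme of the special fiber of $\cX$ on which $\eta$ kills $\mathfrak{l}$. At a geometric point of the special fiber, $\ker\eta$ is a free direct summand. It is non-zero, since $A[u^{\infty}]$ has a non-trivial connected part. So the $Y_{\mathfrak{l}}$ cover the special fiber, and every irreducible vertical cycle $C$ on $\cW$ lies over one of them.

Assume first that $\mathfrak{l}\not\subseteq\Lambda'$. On $Z(T_{1},\phi_{1})$, the tuple $x$ is integral at $v$, and $x^{-}\equiv(1\ 0)$ modulo $p^{N}$ by Equation \eqref{support}. This says that the composition of $\eta$ with the adjoint $x^{\dagger}:A \to A_{0}^{r}$ is the projection $(\mathcal{O}_{v}/p^{N})^{n}\to(\mathcal{O}_{v}/p^{N})^{r}$ to the first $r$ coordinates. The same identity holds on the Zariski closure, and there $A_{0}[u^{\infty}]$ is \'{e}tale. Thus $\ker\eta\subseteq\Lambda'$ at every point of this closure. Consequently $\cZ_{1}$ does not meet $C$.

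Assume now that $\mathfrak{l}\subseteq\Lambda'$. The traces of the matrices $y$ with image in $\mathfrak{l}$ fill up $\mathcal{O}_{v}/p^{N}$, so one of these matrices satisfies $\chi(y)\neq1$. The automorphism of $\cW$ which replaces $\eta$ by $\eta \circ u(y)$ is the identity over $Y_{\mathfrak{l}}$, because the image of $u(y)-1$ lies in $\mathfrak{l}$. Hence it fixes $C$. On the other hand, it multiplies the class of $\cZ_{1}$ by $\chi(y)^{\pm1}$. Therefore $\cZ_{1} \cdot C=0$.
\end{proof}

\subsection{The Local Indices}

Let $w$ be a place which is not split over $F$, and let $T\gg0$ have size $n$. We denote by $\Int_{w}(T,\Phi)$ the Kudla--Rapoport intersection number on $\cX$. It is the degree at $w$ of the derived intersection of the $n$ special divisors along the locus where the moment matrix is $T$, weighted by $\Phi$. We put $\Int(T,\Phi)=\sum_{w}\Int_{w}(T,\Phi)\log q_{w}$, the sum being over these places.

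\begin{prop}
The sum of the local indices of $\cZ_{1}$ and $\cZ_{2}$ at the finite places is
\[\sum_{T}\Int(T,\Phi)\,Q_{P_{1},P_{2}}(T),\]
where $T\gg0$ runs over the matrices with diagonal blocks $T_{1}$ and $T_{2}$. \label{finindex}
\end{prop}

\begin{proof}
Consider a geometric point of $\cX$, in the fiber over $w$, which lies under both cycles. It carries $n$ quasi-homomorphisms $x=(x_{1},x_{2})$. Some prime in $R$ is different from the residue characteristic. By part $(i)$ of Lemma \ref{testprop} at that prime, $T(x)$ is invertible. Hence $x:A_{0}^{n} \to A$ is an $E$-linear quasi-isogeny, and $T(x)\gg0$. If $w$ is split over $F$ this is impossible, since the signature condition gives $\dim A[w^{\infty}]=n\dim A_{0}[w^{\infty}]-1$. So the local index at such a place is 0.

Let $w$ be non-split. Raising the level at a prime $q \in R$ gives a cover which is finite and \'{e}tale at $w$, and multiplies all intersection numbers at $w$ by its degree. By positivity, two tuples with moment matrix $T_{i}$ which are congruent modulo a large power of $q$ are equal. We may therefore assume that every connected component of $\cZ(T_{i})$ over $\mathcal{O}_{E,w}$ is a closed subscheme of $\cX$. The product of the two derived classes on $\cX$ is then a 0-cycle on $\cZ(T_{1})\times_{\cX}\cZ(T_{2})$. The matrix $T(x)$ is locally constant on this scheme, and the part of the 0-cycle on which it equals $T$ has degree $\Int_{w}(T,\Phi)$.

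Intersection products with supports commute with the smooth pull-back to $\cW$ and with Chern classes on the supports. Hence $(\cZ_{1}\cdot\Xi\overline{\cZ}_{2})_{w}$ is obtained by weighting each point of this 0-cycle by the degree of $P_{1}(x_{1})\overline{P}_{2}(x_{2})\Xi$ on the fiber of $\cW$. We compute this degree in $\ell$-adic cohomology. By the definition of $\Xi$ and Equation \eqref{Qdef}, it equals $Q_{P_{1},P_{2}}(T)$.
\end{proof}

\subsection{Zeta Integrals at Split Places}

Let $\pi$ satisfy conditions $(a)$ and $(b)$. For vectors $f_{1}$ and $f_{2}$ in $\pi_{v}$, and Schwartz functions $\phi$ and $\phi'$ on $\V_{v}^{r}$, the local doubling zeta integral at the center is
\begin{equation}
\mathfrak{Z}_{v}(\phi,\phi';f_{1},f_{2})=\int_{G(F_{v})}\big(\omega(g)\phi,\phi'\big)\overline{\big(\pi_{v}(g)f_{1},f_{2}\big)}dg. \label{zeta}
\end{equation}
It converges absolutely, since $\pi_{v}$ is tempered (see \cite{Y}). If $v$ is split, we use the model from Equation \eqref{GJmodel} and define
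\[\vartheta(\phi,f)=\int_{GL_{n}(F_{v})}\overline{\widehat{\phi}(Y)}|\det Y|^{r}\pi_{v}(Y^{-1})f\,d^{\times}Y\in\pi_{v}.\]
This is a Godement--Jacquet integral at the center, so it converges. Write $\big(\omega(g)\phi,\phi'\big)$ as an integral over $Y$, and take $g^{-1}Y$ as a new variable. For compatible measures this gives
\begin{equation}
\mathfrak{Z}_{v}(\phi,\phi';f_{1},f_{2})=\big(\vartheta(\phi',f_{2}),\vartheta(\phi,f_{1})\big). \label{factor}
\end{equation}
The double integral converges absolutely, by the functional equation of Harish-Chandra's spherical function. We also have
\begin{equation}
\vartheta(\omega(h)\phi,f)=\pi_{v}(h)\vartheta(\phi,f)\qquad\text{for }h \in H(F_{v})=GL_{n}(F_{v}). \label{thetaequiv}
\end{equation}

Suppose that $\pi$ is unramified at $\Sigma$. By Equation \eqref{thetaequiv} there is a character $\chi_{\pi}$ of $\mathbb{T}$ such that $\vartheta(\omega(t)\phi,f)=\overline{\chi_{\pi}(t)}\vartheta(\phi,f)$ for $U$-invariant $\phi$. This is the system of Hecke eigenvalues of the local theta lifts of $\pi$. We denote its kernel $\mathfrak{m}_{\pi}$.

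\begin{prop}
Let $v$ lie over a prime in $R$. If $N$ is large enough, there are $f_{1}$ and $f_{2}$ in $\pi_{v}$ with $\mathfrak{Z}_{v}(\phi_{1,v},\phi_{2,v};f_{1},f_{2})\neq0$. \label{zetanonzero}
\end{prop}

\begin{proof}
Let $\pi_{v}^{\chi}$ be the subspace on which $J$ acts by $\chi$. We first show that it is non-zero. A holomorphic cusp form in $\pi$ has a non-zero Fourier coefficient of positive definite index. After conjugation in the Levi subgroup, this gives a non-zero functional $\lambda$ on $\pi_{v}$ with $\lambda\circ\pi_{v}(u(y))=\psi(-\tr y)\lambda$. Choose $f$ with $\lambda(f)\neq0$. The conjugate of $J$ by $\diag(1,\beta)$ is the product of $u\big(\beta M_{r}(\mathcal{O}_{v})\big)$ and a group of block upper triangular matrices. On the first factor the conjugate of $\chi$ is $\psi(-\tr y)$. On the second it is trivial, and that factor shrinks to the identity as $N\to\infty$. So for large $N$, projecting $f$ to the corresponding eigenspace does not change $\lambda(f)$. Thus $\pi_{v}^{\chi}\neq0$.

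By part $(ii)$ of Lemma \ref{testprop}, the map $\vartheta(\phi_{1,v},\cdot)$ is a non-zero multiple of $\pi_{v}(\diag(1,\beta))^{-1}$ followed by the projection to $\pi_{v}^{\chi}$. Its image is therefore all of $\pi_{v}^{\chi}$. In particular, $\mathfrak{Z}_{v}(\phi_{1,v},\phi_{1,v};\cdot,\cdot)\neq0$. By the symmetry, also $\mathfrak{Z}_{v}(\phi_{2,v},\phi_{2,v};\cdot,\cdot)\neq0$ for large $N$. Equation \eqref{factor} then gives $f_{2}$ with $\vartheta(\phi_{2,v},f_{2})\neq0$. This vector lies in $\pi_{v}^{\chi}$ by Equation \eqref{thetaequiv}, so it equals $\vartheta(\phi_{1,v},f_{1})$ for some $f_{1}$. The zeta integral is its squared norm.
\end{proof}

\section{Heights and Central Derivatives \label{Main}}

In this Section we compare the local indices with the derivative of an Eisenstein series, and deduce the theorems from the Introduction.

\subsection{Differentiating the Arithmetic Siegel--Weil Formula}

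Let $\Phi=\phi_{1}\otimes\overline{\phi}_{2}$ for an admissible pair. Let $\mathrm{E}(g,s,\Phi)$ be the Siegel Eisenstein series on $G_{n}(\A)$ attached to the standard Siegel--Weil section of $\phi^{0}\otimes\Phi$. It vanishes at $s=0$, since $\V$ is incoherent. We write $\mathrm{E}'(g,\Phi)$ for its derivative there. For a basis $x$ of $V^{\tau}_{\tau}$, the Green form of Garcia and Sankaran is the top degree form
\[\mathfrak{g}(x)=\int_{1}^{\infty}\nu^{\circ}(\sqrt{t}x)\frac{dt}{t}\]
on $\mathcal{D}$, where $\nu$ is taken for $e=n$. The following theorem is known.

\begin{thm}
There is a constant $c\neq0$, depending only on $\cX$, such that for every admissible pair and every $\bp=\bn(b)\bm(a) \in G_{n}(F_{\infty})$ we have
\[c\,\mathrm{E}'(\bp,\Phi)=\sum_{T\gg0}\Int(T,\Phi)\mathrm{W}_{T}(\bp)+\sum_{\tau}\int_{X_{\tau}}\sum_{x\in(V^{\tau})^{n}}\Phi(x)\mathfrak{g}(xa_{\tau})\mathrm{W}_{T(x)}(\bp).\] \label{ASW}
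\end{thm}

The singular Fourier coefficients of the left hand side vanish because $\Phi$ has non-singular support at two split places (Lemma \ref{testprop}); see Part 3 of \cite{LZ}. The identity for a non-singular coefficient is due to Li and Zhang \cite{LZ} at the inert places, and to Li and Liu \cite{LL2} at the ramified places. At the real places it is due to Liu \cite{L1}, and in the form used here to Garcia and Sankaran \cite{GS}. These identities are established for each $T$ separately, with a common constant, in Sections 8 and 10 of \cite{LL1} and Section 4 of \cite{LL2}. Their hypotheses hold because every non-split finite place of $F$ is odd and unramified over $\Q$, and all our data at the rational prime below it are spherical.

\medskip

Let $\iota:G \times G \to G_{n}$ be the doubling embedding, normalized so that $\iota(g_{1},g_{2})$ takes $\phi\otimes\overline{\phi'}$ to $\omega(g_{1})\phi\otimes\overline{\omega(g_{2})\phi'}$. Write the complexified Lie algebra of $G_{n}(F_{\infty})$ as $\mathfrak{p}^{+}\oplus\mathfrak{k}\oplus\mathfrak{p}^{-}$. The entries of the matrix of operators $T(D)$ are the images under $\omega$ of a basis of $\mathfrak{p}^{+}$. This basis is the same for all signatures, because the Lie algebra acts by universal formulae in $x$ and $\nabla$. Given $P_{1}$ and $P_{2}$ in $\cP$, we may thus define
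\[\mathsf{Q}=Q_{P_{1},P_{2}}\big(T(D)\big) \in U(\mathfrak{p}^{+}).\]
By Equation \eqref{Qdef}, $\mathsf{Q}$ acts in every signature as $\big\langle P_{1}(D),\overline{P}_{2}(D)\big\rangle$, where the two factors operate on the first and the last $r$ variables respectively. We put
\[\mathcal{E}(g_{1},g_{2})=c\,(\mathsf{Q}\mathrm{E}')\big(\iota(g_{1},g_{2}),\Phi\big),\]
with $\mathsf{Q}$ acting by right differentiation.

\begin{prop}
The $(T_{1},T_{2})$th Fourier coefficient of $\mathcal{E}$ at $\big(\bm(a_{1}),\bm(a_{2})\big)$ equals $\mathrm{W}_{T_{1}}(\bm(a_{1}))\mathrm{W}_{T_{2}}(\bm(a_{2}))$ times
\[\sum_{T}\Int(T,\Phi)\,Q_{P_{1}^{a_{1}},P_{2}^{a_{2}}}(T)+\sum_{\tau}I_{\tau}.\]
Here $T\gg0$ runs over the matrices with diagonal blocks $T_{1}$ and $T_{2}$, and $I_{\tau}$ is as in Proposition \ref{archindex}. \label{ASWcoeff}
\end{prop}

\begin{proof}
Let $\mathbf{e}_{T}$ be the $T$th Fourier coefficient of $c\,\mathrm{E}'$, as a function on $G_{n}(F_{\infty})$. It transforms by $\kappa$ under $K_{\infty}$. Put $a=\diag(a_{1},a_{2})$. We must evaluate $(\mathsf{Q}\mathbf{e}_{T})(\bm(a))$.

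Let $T\gg0$, and choose $x\in\V_{\infty}^{n}$ with $T(x)=T$. Theorem \ref{ASW} and the Iwasawa decomposition give $\mathbf{e}_{T}(g)=\Int(T,\Phi)\omega(g)\phi^{0}(x)$ for all $g$. By harmonicity, $\omega(\mathsf{Q})\phi^{0}=\langle P_{1},\overline{P}_{2}\rangle\phi^{0}$. These matrices $T$ therefore contribute the first sum.

Every other $T$ with $\mathbf{e}_{T}\neq0$ is the moment matrix of a basis of $V^{\tau}$, for a unique $\tau$. By unfolding, $\mathbf{e}_{T}(\bp)/\mathrm{W}_{T}(\bp)$ is then a finite linear combination of values of the function $h(x)=\int_{\mathcal{D}}\mathfrak{g}(x)$. We proceed in three steps.

\emph{Step 1: the lowering operators on $\mathbf{e}_{T}$.} Use the notation from the proof of Proposition \ref{diffeq}, with $e=n$. The operators $\sum_{b}\partial_{bj}\partial'_{bl}$ form a basis of the component $\mathfrak{p}^{-}_{\tau}$. Associate to such an operator the form obtained from $\Pi\gamma$ by deleting $\sigma_{j}$ and $\sigma'_{l}$, with the sign given by contraction in the free exterior algebra on these symbols. The group $K_{\infty}$ acts on the $\sigma_{j}$ and $\sigma'_{l}$ dually to its action on the $\partial_{bj}$ and $\partial'_{bl}$. After scaling, we thus get a linear map $Y\mapsto\nu_{Y}$ on $\mathfrak{p}^{-}_{\tau}$ with
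\[\nu_{\sL_{j}}=\nu_{j}\qquad\text{and}\qquad\omega(\mathbf{k})\nu_{Y}=\kappa(\mathbf{k})\nu_{\mathrm{Ad}(\mathbf{k})Y}\quad\text{for }\mathbf{k} \in K_{\infty}.\]
We claim that for all $Y\in\mathfrak{p}^{-}_{\tau}$ and $g \in G_{n}(F_{\infty})$ we have
\begin{equation}
(Y\mathbf{e}_{T})(g)=-\int_{X_{\tau}}\sum_{T(x)=T}\Phi(x)\,\omega(g)\nu_{Y}(x). \label{lowE}
\end{equation}

Let $x(t)=(\sqrt{t_{j}}x_{j})_{j}$ and $h_{j}(t)=\int_{\mathcal{D}}\nu_{j}^{\circ}(x(t))$. By Equations \eqref{lowering} and \eqref{scalar} in one variable, applying $t_{l}\partial/\partial t_{l}$ for $l \neq j$ replaces the factor $\varphi^{1,\circ}(\sqrt{t_{l}}x_{l})$ of the integrand by $-dd^{c}\varphi^{0,\circ}(\sqrt{t_{l}}x_{l})$. The integrands are rapidly decreasing, since $x$ is a basis. Stokes' Theorem therefore gives $t_{l}\partial h_{j}/\partial t_{l}=t_{j}\partial h_{l}/\partial t_{j}$. Differentiating $h(x(t))=\int_{1}^{\infty}\sum_{l}h_{l}(st)\frac{ds}{s}$ and using this relation, we get $t_{j}\frac{\partial}{\partial t_{j}}h(x(t))=-h_{j}(t)$. This is Equation \eqref{lowE} for $Y=\sL_{j}$ and $g$ in the Siegel parabolic subgroup.

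Both sides of Equation \eqref{lowE} have the same equivariance under $K_{\infty}$. The conjugates of the $\sL_{j}$ under the intersection of $K_{\infty}$ with the Levi subgroup span $\mathfrak{p}^{-}_{\tau}$. Hence the equation holds on the parabolic subgroup for all $Y$, and so it holds for all $g$.

\emph{Step 2: $\sL\mathsf{Q}\mathbf{e}_{T}=\mathsf{Q}\sL\mathbf{e}_{T}$.} The commutator $[\sL,\mathsf{Q}]$ lies in $U(\mathfrak{p}^{+})(\C+\mathfrak{k})$. On all vectors which transform by $\kappa$ it therefore acts as one and the same element $\mathsf{Q}' \in U(\mathfrak{p}^{+})$. Apply this to $\phi^{0}\in\cS(\V_{\infty}^{n})$. The operator $\sL$ kills $\phi^{0}$, and by harmonicity it kills $\langle P_{1},\overline{P}_{2}\rangle\phi^{0}$ as well. So $\omega(\mathsf{Q}')\phi^{0}=0$. As the entries of $T(x)$ are algebraically independent on $\V_{\infty}^{n}$, the terms of highest degree show that $\mathsf{Q}'=0$.

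\emph{Step 3: integration.} We have
\[\omega(\mathsf{Q})\nu=\langle\nu_{P_{1}}\wedge\overline{\varphi}_{P_{2}}\rangle+\langle\varphi_{P_{1}}\wedge\overline{\nu}_{P_{2}}\rangle,\]
and the contraction $\langle\ \cdot\ \rangle$ is integration against $\Xi$ over the fibers of $W_{\tau}$. Put
\[y_{T}(t)=\frac{(\mathsf{Q}\mathbf{e}_{T})(\bm(a_{t}))}{t^{k_{\tau}}\mathrm{W}_{T}(\bm(a_{t}))}.\]
By Steps 1 and 2 and Equation \eqref{lowering}, $-ty_{T}'(t)$ is the part of the inner integral of $I_{\tau}$ which comes from the pairs with $T(x_{1},x_{2})=T$.

On a function which transforms by $\kappa$, the operator $\mathsf{Q}$ acts through the enveloping algebra of the parabolic subgroup. Hence $y_{T}(t)$ is bounded by a power of $t$ times finitely many derivatives of $h$ at the points $xa_{t}$. These decay exponentially in $t$, because $\rho(x,\cdot)$ is positive and proper on $\mathcal{D}$ when $x$ is a basis. So $y_{T}(1)=-\int_{1}^{\infty}y_{T}'(t)dt$. Summing over $T$ gives $I_{\tau}$, the sum being absolutely convergent by the estimates in the proof of Lemma \ref{limit}.
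\end{proof}

\subsection{The Main Results}

Fix an admissible pair. Let $K_{f}$ be an open subgroup of the standard maximal compact subgroup of $G(\A_{f})$ which fixes $\phi_{1}$ and $\phi_{2}$.

\begin{thm}
There is a form $\mathcal{K}\in\mathcal{M}(K_{f})\otimes\overline{\mathcal{M}(K_{f})}$ whose coefficient at $(T_{1},P_{1},g_{1};T_{2},P_{2},g_{2})$ is the height pairing
\[\big\langle\cZ(T_{1},P_{1},\omega(g_{1})\phi_{1}),\cZ(T_{2},P_{2},\omega(g_{2})\phi_{2})\big\rangle.\]
Its component at $(P_{1},P_{2})$ is the function
\begin{equation}
\mathcal{E}(g_{1},g_{2})+\sum_{\tau}\mathcal{G}_{\tau}\big(\theta_{\tau}(g_{1},P_{1},\phi_{1}),\theta_{\tau}(g_{2},P_{2},\phi_{2})\big). \label{kernel}
\end{equation} \label{modular}
\end{thm}

\begin{proof}
The function in Equation \eqref{kernel} is well-defined by Corollary \ref{homtriv}. In each variable it is invariant under $G(F)$ and $K_{f}$. It is equivariant under $K_{\infty} \times K_{\infty}$ as required: for the theta functions this was noted above, and for $\mathcal{E}$ it holds because $\mathsf{Q}\mapsto\omega(\mathsf{Q})\phi^{0}$ is injective and equivariant. On $G(F_{\infty}) \times G(F_{\infty})$, Propositions \ref{ASWcoeff}, \ref{finindex}, and \ref{archindex} show that its Fourier expansion is
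\[\sum_{T_{1},T_{2}\gg0}\big\langle\cZ(T_{1},P_{1}^{a_{1}},\phi_{1}),\cZ(T_{2},P_{2}^{a_{2}},\phi_{2})\big\rangle\mathrm{W}_{T_{1}}(\bp_{1})\overline{\mathrm{W}_{T_{2}}(\bp_{2})}.\]

It remains to show that right translation by elements $g_{i} \in G(\A_{\Sigma})$ amounts to replacing the $\phi_{i}$ by the admissible pair of functions $\omega(g_{i})\phi_{i}$. This is clear for the theta functions. The translate of a standard Siegel--Weil section differs from the standard section of the translated function by $s$ times a holomorphic section. At a split place, the degenerate principal series at $s=0$ is irreducible, so it consists of Siegel--Weil sections. The two derivatives thus differ by the value at $s=0$ of an incoherent Eisenstein series, which is 0.
\end{proof}

Let $\pi$ satisfy $(a)$, $(b)$, and $(c)$, with $\pi_{\infty}=\pi_{\sV}$. Enlarge $R$ so that $\pi$ is unramified at $\Sigma$. Fix a non-zero $P\in\cP$, and let $f_{1}$ and $f_{2}$ be factorizable forms in $\pi$ with archimedean component $P\phi^{0}$. As $\mathcal{M}(K_{f})$ is finite-dimensional, there are finitely many $T_{ij}\gg0$, $P_{ij}\in\cP$, and $g_{ij} \in G(\A_{\Sigma})$ such that
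\[\int_{G(F) \backslash G(\A)}\mathcal{F}_{P}(g)\overline{f_{i}(g)}dg=\sum_{j}c_{\mathcal{F}}(T_{ij},P_{ij},g_{ij})\qquad\text{for all }\mathcal{F}\in\mathcal{M}(K_{f}).\]
We define the \emph{arithmetic theta lifts}
\[\Theta_{i}=\sum_{j}\cZ\big(T_{ij},P_{ij},\omega(g_{ij})\phi_{i}\big),\qquad i=1,2.\]
If the special cycles were known to form a modular form in the Chow group, the generic fiber of $\Theta_{i}$ would be its Petersson product with $f_{i}$. By Proposition \ref{flat}, the cycles $\Theta_{1}$ and $\Theta_{2}$ satisfy the hypothesis of Lemma \ref{height}.

Assume that the $\phi_{i}$ are factorizable. Let $S$ be a finite set of finite places, containing those over $R$, outside which $\phi_{i,v}=\mathbf{1}_{\Lambda_{v}^{r}}$ and $f_{1,v}=f_{2,v}$ is a spherical unit vector. The superscript $S$ removes the Euler factors at $S$ and at infinity. Put $b^{S}(s)=\prod_{j=1}^{n}L^{S}(2s+j,\eta_{E/F}^{n-j})$. Let $\mathfrak{Z}_{\infty}$ be the integral from Equation \eqref{zeta} over $G(F_{\infty})$, with all four arguments equal to $P\phi^{0}$. It is the integral of the squared absolute value of a non-zero matrix coefficient of $\pi_{\sV}$, so $\mathfrak{Z}_{\infty}>0$.

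\begin{thm}
For every choice in the definition of $\Theta_{1}$ and $\Theta_{2}$ we have
\[\langle\Theta_{1},\Theta_{2}\rangle=C\cdot\frac{(L^{S})'(\frac{1}{2},\pi)}{b^{S}(0)}\cdot\mathfrak{Z}_{\infty}\prod_{v \in S}\mathfrak{Z}_{v}(\phi_{1,v},\phi_{2,v};f_{1,v},f_{2,v}),\]
where $C\neq0$ depends only on $\cX$ and on the Haar measures. In particular, $C$ is independent of $\pi$ and of the weight. \label{main}
\end{thm}

\begin{proof}
By Theorem \ref{modular}, $\langle\Theta_{1},\Theta_{2}\rangle$ is the integral of the function from Equation \eqref{kernel}, for $P_{1}=P_{2}=P$, against $\overline{f_{1}(g_{1})}f_{2}(g_{2})$. The terms $\mathcal{G}_{\tau}$ contribute 0, by Lemma \ref{dichotomy}. What remains is $c$ times the derivative at $s=0$ of
\[I(s)=\iint(\mathsf{Q}\mathrm{E})\big(\iota(g_{1},g_{2}),s,\Phi\big)\overline{f_{1}(g_{1})}f_{2}(g_{2})dg_{1}dg_{2}.\]
Now $\mathsf{Q}\mathrm{E}$ is the Eisenstein series of a holomorphic section. At $s=0$ this is the Siegel--Weil section of $\langle P\phi^{0},\overline{P\phi^{0}}\rangle\otimes\Phi$. The doubling method \cite{GPR} gives
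\[I(s)=\frac{L^{S}(s+\frac{1}{2},\pi)}{b^{S}(s)}\mathfrak{Z}_{\infty}(s)\prod_{v \in S}\mathfrak{Z}_{v}(s).\]
The spherical computation at the places which ramify in $E$ is in Section 3 of \cite{LL2}. By temperedness, the remaining local integrals converge absolutely near $s=0$ (see \cite{Y}). Their values there are the integrals from Equation \eqref{zeta}, up to Weil constants which we absorb into $C$.

The number $b^{S}(0)$ is finite and non-zero. Moreover, $L^{S}(\frac{1}{2},\pi)=0$. Indeed, $I(0)=0$ for all data, and Proposition \ref{zetanonzero} provides data for which no local integral vanishes. Differentiating the product now gives the formula.
\end{proof}

\begin{cor}
Let $\pi$ satisfy $(a)$, $(b)$, and $(c)$, and assume that $L'(\frac{1}{2},\pi)\neq0$. For every large enough $N$, the localization $(CH^{0})_{\mathfrak{m}_{\pi}}$ contains a non-zero combination of special cycles. \label{BB}
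\end{cor}

\begin{proof}
Take spherical data outside $R$, and take the vectors from Proposition \ref{zetanonzero} at the places over $R$. The local factors of a tempered representation are finite and non-zero at $\frac{1}{2}$. Hence $\langle\Theta_{1},\Theta_{2}\rangle\neq0$ by Theorem \ref{main}. The generic fibers of the $\Theta_{i}$ lie in $CH^{0}$ by Corollary \ref{homtriv}.

Suppose that both vanish in the localization. Then some $t\in\mathbb{T}$ with $\chi_{\pi}(t)\neq0$ annihilates both. Let $\Theta_{i}'$ be the lifts for the admissible pair $\big(\omega(t)\phi_{1},\omega(t)\phi_{2}\big)$, formed with the same $T_{ij}$, $P_{ij}$, and $g_{ij}$. Their generic fibers vanish in the Chow group, so $\langle\Theta_{1}',\Theta_{2}'\rangle=0$ by Lemma \ref{height}. But Theorem \ref{main} and Equation \eqref{factor} give $\langle\Theta_{1}',\Theta_{2}'\rangle=|\chi_{\pi}(t)|^{2}\langle\Theta_{1},\Theta_{2}\rangle\neq0$, a contradiction.
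\end{proof}

\subsection{Symmetric Powers and Relations to Other Works}

The following special case shows what the freedom in the weight provides.

\begin{cor}
Let $f$ be a newform without CM, of any even weight, for $\Gamma_{0}(M)$. Let $r$ be odd and let $F/\Q$ be cyclic of odd degree $d>1$. Assume that the prime divisors of $2M\,\mathrm{disc}(F)$ split in $\K$. Let $\mu$ be a ring class character of $E$ which is ramified only over primes split in $\K$. If the $L$-function of $(Sym^{2r-1}f)_{E}\otimes\mu$ has a simple zero at its center, then the corresponding variety $W$ carries a homologically trivial special cycle of infinite order. Such a cycle can be chosen to survive localization at the Hecke eigenvalues determined by $f$ and $\mu$. \label{sym}
\end{cor}

\begin{proof}
By \cite{NT} and \cite{AC}, $(Sym^{2r-1}f)_{E}\otimes\mu$ is a cuspidal representation of $GL_{n}(\A_{E})$. It is tempered and conjugate-symplectic, and its infinitesimal character is regular and symmetric about 0. By \cite{Mo}, every member of the corresponding packet of $G(\A)$ occurs in the discrete spectrum. Choose the holomorphic discrete series at the real places. At the places over primes which do not split in $\K$, the packet contains the constituents of an unramified unitary principal series, and we choose the spherical one. The resulting $\pi$ is cuspidal, since $\pi_{\infty}$ is tempered \cite{Wa}. It satisfies $(a)$, $(b)$, and $(c)$, so Corollary \ref{BB} applies.
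\end{proof}

When $f$ has weight 2 we have $k=0$, and the result is due to Li and Liu \cite{LL2}. In that case the generating series is known to be modular in the Chow group \cite{Ra}. For $r=1$, related formulae in higher weight are found in \cite{Zh}, \cite{Q}, and \cite{L3}; the last of these also studies local heights at finite places for general weights.

Several of our tools have precedents. The use of regular supports goes back to \cite{YZZ} and \cite{L1}. The construction of Green forms by transgression is taken from \cite{GS}, and the use of finitely many Fourier coefficients in place of modularity from \cite{LL1}. The functions in Equation \eqref{test} generalize the $p$-depletion of Heegner points. Schwartz functions of a similar nature occur in $p$-adic interpolation (see \cite{DL}).

Three questions are not answered here. First, Theorem \ref{modular} concerns heights, as does the proof in \cite{GKZ}. We do not prove that the cycles themselves form a modular form in the Chow group when $k>0$; over modular curves this is announced in \cite{Du}. Second, we treat only admissible pairs. Third, the case $F=\Q$ requires a compactification of $W$, and the case of even $rd$ requires a non-split place of bad reduction, where Proposition \ref{flat} does not apply. Proposition \ref{diffeq} and the archimedean part of Proposition \ref{ASWcoeff} use neither the parity of $rd$ nor the Heegner hypothesis, so they remain available in the latter case.

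\end{document}
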